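\documentclass[12pt,a4paper,leqno]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PB}{\mathbb{P}}
\newcommand{\SB}{\mathbb{S}}
\newcommand{\OC}{\mathcal{O}}
\newcommand{\AC}{\mathcal{A}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{\bf Birational atlases on products with a torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be an arbitrary closed smooth manifold. We prove that $M\times\SB^1\times\SB^1$ has an atlas whose transition maps are birational. So does $M\times\SB^1\times\SB^k$ for every $k\geq 1$. This settles the stable form of the existence problem for real birational structures, with a two-dimensional factor that is independent of~$M$.
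\end{abstract}

\section{Introduction and main results}\label{sec-1}

All manifolds below are smooth (of class $\mathcal C^\infty$) and have no boundary. The compact ones are called \emph{closed}. By a \emph{birational map of $\R^m$} we mean an $m$-tuple $z=(z_1,\dots,z_m)$ of rational functions that generates the field $\R(X_1,\dots,X_m)$ over $\R$. Such maps form a group under composition, the real Cremona group. A smooth atlas on an $m$-dimensional manifold is said to be \emph{birational} if each of its transition maps agrees, near each point of its domain, with a birational map of $\R^m$ that is regular at that point.

Affine, projective and flat conformal structures give birational atlases. Hence all closed surfaces and all hyperbolic manifolds have them. So does every nonsingular real algebraic variety that is covered by Zariski open subsets isomorphic to Zariski open subsets of $\R^m$. These are the uniformly rational varieties, cf.~\cite{BB,Gr}. Since the Cremona group is very large, it is not clear that the existence of a birational atlas restricts the topology at all. This leads to two questions, of which the first is usually attributed to Gromov and the second is its stable form.

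\begin{itemize}
\item[(Q1)] Does every closed manifold admit a birational atlas?
\item[(Q2)] Given a closed manifold $M$, is there a nonempty closed manifold $N$ such that $M\times N$ admits a birational atlas?
\end{itemize}

One cannot answer (Q1) by making the manifold a rational variety. By the theorem of Nash and Tognoli \cite{Na,To}, every closed manifold is diffeomorphic to a nonsingular real algebraic set. However, Nash's conjecture that in the connected case this set can be chosen rational fails in each dimension greater than one, by results of Comessatti, Koll\'ar and Viterbo, cf.~\cite{Kh,Ma}.

In dimension three there are two related positive results. Koll\'ar \cite{Ko} realized every closed connected $3$-manifold as the real locus of a Moishezon threefold birational to $\PB^3$. Kwon and Sullivan \cite{KS} constructed atlases on closed oriented prime $3$-manifolds whose transition maps lie in a group generated by several Lie groups. Holomorphic birational atlases have been studied by Dloussky \cite{Dl} and Zhao \cite{Zh1,Zh2}. They need not exist; for instance, a nonprojective K3 surface has none, cf.~\cite{Dl}. We know of no published existence theorem that applies to all closed manifolds in higher dimensions, even in the stable sense.

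We answer (Q2) affirmatively. Moreover, a single surface $N$ serves for all $M$.

\begin{theorem}\label{th-1-1}
For every closed manifold $M$, the product $M\times\SB^1\times\SB^1$ admits a birational atlas.
\end{theorem}

No assumption is made on the dimension, the fundamental group or the tangent bundle of~$M$. Thus a counterexample to (Q1), if there is one, cannot be detected by any obstruction that survives multiplication by the torus. We do not settle (Q1) itself, nor do we decide whether one circle factor always suffices.

The torus can be replaced by many other manifolds. Call a birational atlas on a manifold $N$ \emph{directed} if there is a vector field on $N$ that is equal to $\partial/\partial X_1$ in each chart of the atlas.

\begin{theorem}\label{th-1-2}
Let $N$ be a manifold of dimension at least $2$ that admits a directed birational atlas. Then $M\times N$ admits a birational atlas for every closed manifold $M$.
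\end{theorem}

\begin{corollary}\label{cor-1-3}
Let $F$ be a manifold of positive dimension that admits a birational atlas. Then $M\times\SB^1\times F$ admits a birational atlas for every closed manifold $M$.
\end{corollary}

\begin{example}\label{ex-1-4}
The two stereographic projections form a birational atlas on $\SB^k$. Hence $M\times\SB^1\times\SB^k$ admits a birational atlas for all $k\geq1$. In particular, every closed simply connected $n$-manifold is a direct factor of a closed $(n+3)$-manifold that has a birational atlas and an infinite cyclic fundamental group.
\end{example}

The atlases are obtained from developing maps of a very simple form. These maps are not immersions in general, so we need one more notion.

Let $X$ be a real analytic manifold of dimension $m$, and let $E\colon X\to\R^m$ be an analytic map whose differential is invertible on a dense subset of $X$. The inverse image under $E$ of any proper algebraic subset of $\R^m$ is then nowhere dense. Consequently, for each birational map $z$ of $\R^m$, the composite $z\circ E$ is defined on a dense open subset of $X$. We say that $E$ is \emph{locally birational} if for each point of $X$ one can choose $z$ so that $z\circ E$ extends to an analytic chart on a neighborhood of that point.

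\begin{theorem}\label{th-1-5}
Let $W\subseteq\R^d$ be a compact connected nonsingular real algebraic set of dimension $n\geq1$. There exist a polynomial map $\xi\colon W\to\R^n$, a polynomial function $\theta\colon W\to\R$ and a polynomial $h\in\R[X_1,\dots,X_n]$ such that the map
\begin{equation*}
E\colon W\times\R\times\R\to\R^{n+2},\qquad
E(w,s,u)=\bigl(\xi(w),\ \theta(w)+h(\xi(w))\,s,\ u\bigr),
\end{equation*}
is locally birational.
\end{theorem}

The algebraic set $W$ need not be rational, and the singularities of $\xi$ can be arbitrarily complicated. What matters is that $h\circ\xi$ vanishes to high order on a suitable hypersurface of $W$. Under $E$, translations in $s$ and $u$ correspond to polynomial automorphisms of $\R^{n+2}$, which allows us to pass to the torus. Nevertheless, the transition maps themselves cannot be made polynomial.

\begin{example}\label{ex-1-6}
Suppose that the transition maps of an atlas on a connected $m$-manifold are restrictions of polynomial automorphisms of $\R^m$. Analytic continuation of a chart then immerses the universal cover in $\R^m$, so this cover is parallelizable. Since $w_2(\C\PB^2)\neq0$, no product $\C\PB^2\times(\SB^1)^k$ has such an atlas.
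\end{example}

Section~\ref{sec-2} contains the algebraic preparation. In Section~\ref{sec-3} we construct the charts and prove the results stated above. Besides standard commutative algebra, the only result used without proof is the Nash--Tognoli theorem quoted earlier, cf.~\cite[Theorem~14.1.10]{BCR}.

\section{Birational coordinates along an algebraic set}\label{sec-2}

For a point $a$ in $\R^k$, we write $\OC_{k,a}$ for the local ring of rational functions on $\R^k$ that are regular at~$a$.

We begin with a standard fact on generic projections, which we need for schemes that may be nonreduced. The idea of using such projections to find affine charts on a modification comes from the proof that blowups of uniformly rational varieties along smooth centers are uniformly rational, cf.~\cite{BB,Gr}.

\begin{lemma}\label{lem-2-1}
Let $B=\R[T_1,\dots,T_d]/I$, let $p\in\R^d$ be a zero of the ideal $I$, and let $B_p$ be the local ring of $B$ at $p$. Let $k$ be a positive integer such that $\dim B\leq k-1$ and the Zariski tangent space of $\operatorname{Spec}B$ at $p$ has dimension at most $k$. Then there exists a linear map $\lambda\colon\R^d\to\R^k$ for which the induced homomorphism
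\begin{equation*}
\OC_{k,\lambda(p)}\to B_p
\end{equation*}
is surjective.
\end{lemma}

\begin{proof}
We may assume that $p=0$. Let $Z$ be the closure in $\PB^d(\C)$ of the set of complex zeros of $I$. Let $\Gamma\subseteq\PB^{d-1}(\C)$ be the union of two sets: the closure of the image of $Z\setminus\{0\}$ under projection from $0$, and the projectivization of the complexified Zariski tangent space at $0$. Then $\dim\Gamma\leq k-1$. Hence there are real linear forms $\lambda_1,\dots,\lambda_k$ with no common zero on $\Gamma$. Put $\lambda=(\lambda_1,\dots,\lambda_k)$.

The set $\Gamma$ contains the points of $Z$ at infinity. Therefore $\lambda$ makes $B$ a finite module over the polynomial ring in $k$ variables. Furthermore, $0$ is the only complex zero of $I$ at which $\lambda$ vanishes. It follows that the base change of $B$ to $\OC_{k,0}$ is a local ring. It is thus equal to $B_p$, and $B_p$ is a finite $\OC_{k,0}$-module.

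Since $\lambda$ is injective on the Zariski tangent space, the forms $\lambda_i$ generate the maximal ideal of $B_p$. Both local rings have residue field $\R$, so Nakayama's lemma gives the assertion.
\end{proof}

Let $L$ be a field extension of $\R$ and let $\varphi\in L^m$. A birational map $z$ of $\R^m$ is said to be \emph{defined at $\varphi$} if it can be written as $z=P/Q$, where $P$ is an $m$-tuple of real polynomials and $Q$ is a real polynomial with $Q(\varphi)\neq0$. In that case $z(\varphi)\in L^m$ makes sense. If, in addition, $z'$ is defined at $z(\varphi)$, then $z'\circ z$ is defined at $\varphi$.

The next lemma is a form of the known fact that birational embeddings of codimension at least two are Cremona equivalent, cf.~\cite{Je,MP}. We give a proof because we also need the Jacobian determinant. It is here that two extra dimensions are required.

\begin{lemma}\label{lem-2-2}
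Let $L=\R(\xi_1,\dots,\xi_n,\theta)$, where $\xi_1,\dots,\xi_n$ is a transcendence basis of $L$ over $\R$. Put $m=n+2$ and
\begin{equation*}
\omega=(\xi_1,\dots,\xi_n,\theta,0)\in L^m.
\end{equation*}
If $\varphi\in L^m$ generates $L$ over $\R$, then there exists a birational map $z$ of $\R^m$, with Jacobian determinant $\pm1$, that is defined at $\omega$ and satisfies $z(\omega)=\varphi$.
\end{lemma}

\begin{proof}
Consider two operations on $m$-tuples that generate $L$. The first permutes the entries. The second adds to one entry an element of the field generated over $\R$ by the other entries. Both operations are reversible. Each is effected by a birational map that is defined at the given tuple and has Jacobian determinant $\pm1$. It therefore suffices to transform $\varphi$ into $\omega$ by these operations.

Suppose that the first $j$ entries are already equal to $\xi_1,\dots,\xi_j$, where $0\leq j\leq n$. Among the other $n+2-j$ entries, choose $n-j$ that complete $\xi_1,\dots,\xi_j$ to a transcendence basis. Let $K$ be the field generated by this basis, and let $a$ and $b$ be the two entries left over. Then $L=K(a,b)$ is a finite separable extension of $K$. By the primitive element theorem, $L=K(a+cb)$ for some $c\in\R$.

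Replace $a$ by $a+cb$. The entries other than $b$ now generate $L$, so $b$ can be replaced by any element of $L$. We replace it by $\omega_{j+1}$ and interchange it with the entry in position $j+1$.

Once this has been done for $j=0,\dots,n$, the first $n+1$ entries are $\xi_1,\dots,\xi_n,\theta$. They generate $L$, and hence the last entry can be replaced by $0$.
\end{proof}

For the rest of the paper, $W\subseteq\R^d$ is a compact connected nonsingular real algebraic set of dimension $n\geq1$, and $m=n+2$. The set $W$ is irreducible. Thus the ring $A$ of polynomial functions on $W$ is a domain, and its field of fractions $L$ has transcendence degree $n$. For each $p\in W$, the localization $A_p$ is a regular local ring of dimension $n$. We fix a transcendence basis $\xi=(\xi_1,\dots,\xi_n)\in A^n$ of $L$ and an element $\theta\in A$ with $L=\R(\xi,\theta)$, and we put
\begin{equation*}
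\omega=(\xi,\theta,0)\in A^m.
\end{equation*}
We say that $\varphi\in A^m$ is an \emph{embedding at $p$} if the induced homomorphism $\OC_{m,\varphi(p)}\to A_p$ is surjective.

\begin{proposition}\label{prop-2-3}
There exist birational maps $z^\alpha=P^\alpha/Q^\alpha$ of $\R^m$, where $1\leq\alpha\leq r$, and a nonzero element $q\in\R[\xi]\subseteq A$ with the following properties:
\begin{itemize}
\item[\rm(i)] $Q^\alpha(\omega)$ divides $q$ in $A$, and $z^\alpha$ has Jacobian determinant $\pm1$.
\item[\rm(ii)] The tuples $\varphi^\alpha=z^\alpha(\omega)$ belong to $A^m$, and at each point of $W$ at least one of them is an embedding.
\item[\rm(iii)] The derivations $\partial_i=q\,\partial/\partial\xi_i$ of $L$, where $1\leq i\leq n$, map $A$ into $A$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $p\in W$. Apply Lemma~\ref{lem-2-1} with $B=A$ and $k=m$. We obtain a tuple $\varphi\in A^m$ that is an embedding at $p$. Each coordinate function on $W$ can then be written as $f_i(\varphi)/g(\varphi)$, where $f_i$ and $g$ are polynomials and $g(\varphi(p))\neq0$. Consequently, $\varphi$ generates $L$, and it is an embedding at every point $p'\in W$ with $g(\varphi(p'))\neq0$. By compactness, finitely many such tuples $\varphi^1,\dots,\varphi^r$ suffice for all points of $W$. Lemma~\ref{lem-2-2} provides the maps $z^\alpha=P^\alpha/Q^\alpha$, with $Q^\alpha(\omega)\neq0$.

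Since $A$ is finitely generated, there is a nonzero $b\in A$ such that each derivation $b\,\partial/\partial\xi_i$ maps $A$ into $A$. The nonzero element
\begin{equation*}
a=b\,Q^1(\omega)\cdots Q^r(\omega)
\end{equation*}
is algebraic over $\R(\xi)$. Hence it satisfies an equation $c_la^l+\dots+c_1a+c_0=0$ with $c_j\in\R[\xi]$ and $c_0\neq0$. Then $a$ divides $c_0$ in $A$, and we take $q=c_0$.
\end{proof}

\section{Locally birational maps}\label{sec-3}

We first explain how locally birational maps give rise to atlases.

\begin{lemma}\label{lem-3-1}
Let $X$ be a real analytic manifold of dimension $l$, covered by open subsets $X_i$, and let $E_i\colon X_i\to\R^l$ be locally birational maps. Assume that each point of $X_i\cap X_j$ has a neighborhood on a dense open subset of which $E_j=g\circ E_i$ for some birational map $g$ of $\R^l$. Then $X$ admits a birational atlas.
\end{lemma}

\begin{proof}
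The analytic charts that extend maps of the form $z\circ E_i$, with $z$ birational, cover $X$. Consider two of them, extending $z\circ E_i$ and $z'\circ E_j$. Their transition map is analytic. Near each point $a$ of its domain, it agrees on a dense open set with a birational map $z'\circ g\circ z^{-1}$.

It remains to check that a rational function $P/Q$ which extends analytically to a neighborhood of $a$ is regular at $a$. In this situation $Q$ divides $P$ in the completion of $\OC_{l,a}$. The completion is faithfully flat over $\OC_{l,a}$, so $Q$ divides $P$ in $\OC_{l,a}$.
\end{proof}

The following lemma is the main step. The chart constructed in its proof is an affine modification in the sense of \cite{KZ}.

For a point $p\in W$, let $\AC$ be the ring of germs at $(p,0)$ of analytic functions on $W\times\R^2$. It is a local domain containing $A_p$. We denote by $s=(s_1,s_2)$ the coordinates on $\R^2$ and treat all tuples as column vectors. Congruences between matrices are understood entrywise.

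\begin{lemma}\label{lem-3-2}
Let $\varphi\in A^m$ be an embedding at $p$, and let $\varepsilon$ be a nonzero element of $A$ with $\varepsilon(p)=0$. Let $\Lambda$ be an $m\times2$ matrix over $A$, and let $\partial_1,\dots,\partial_n$ be $\R$-derivations of $A$ such that
\begin{equation}\label{eq-det}
\det(\partial_1\varphi,\dots,\partial_n\varphi,\Lambda)=c\,\varepsilon
\end{equation}
for some nonzero real number $c$. Assume that $\Phi\in\AC^m$ satisfies
\begin{equation}\label{eq-jet}
\Phi\equiv\varphi+\varepsilon^2\Lambda s\pmod{\varepsilon^4\AC}.
\end{equation}
Then there exists a birational map $\zeta$ of $\R^m$ such that $\zeta\circ\Phi$ is defined on a dense open subset of a neighborhood of $(p,0)$ and extends to an analytic chart at $(p,0)$.
\end{lemma}

\begin{proof}
We first choose linear coordinates on $\R^m$ adapted to the hypersurface $\varepsilon^4=0$. Let $J$ be the kernel of the homomorphism
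\begin{equation*}
\R[X_1,\dots,X_m]\to A_p/\varepsilon^4A_p,\qquad X_i\mapsto\varphi_i,
\end{equation*}
and let $B=\R[X_1,\dots,X_m]/J$. Since $\varphi$ is an embedding at $p$, the local ring of $B$ at $\varphi(p)$ is $A_p/\varepsilon^4A_p$. This ring has dimension $n-1$, and its Zariski tangent space has dimension $n$. Moreover, $B$ injects into this local ring. Hence every irreducible component of $\operatorname{Spec}B$ passes through $\varphi(p)$, and $\dim B=n-1$.

By Lemma~\ref{lem-2-1}, there is a linear map $\lambda\colon\R^m\to\R^n$ such that, with $y=\lambda\circ\varphi$, the homomorphism
\begin{equation}\label{eq-onto}
\OC_{n,y(p)}\to A_p/\varepsilon^4A_p,\qquad f\mapsto f(y),
\end{equation}
is surjective. Since $\varepsilon^4$ lies in the square of the maximal ideal of $A_p$, the differentials $dy_1,\dots,dy_n$ form a basis of the cotangent space of $W$ at $p$. Thus $y$ is a system of local coordinates on $W$, and the derivations $\partial/\partial y_j$ map $A_p$ into itself. In particular, $\lambda$ is surjective.

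Complete $\lambda$ to a linear automorphism of $\R^m$ and apply it to $\varphi$, $\Lambda$ and $\Phi$. The hypotheses are preserved, with a different constant $c$. We may therefore write
\begin{equation*}
\varphi=\begin{pmatrix}y\\v\end{pmatrix},\qquad
\Lambda=\begin{pmatrix}\Lambda'\\\Lambda''\end{pmatrix},\qquad
\Phi=\begin{pmatrix}Y\\V\end{pmatrix},
\end{equation*}
where the upper blocks have $n$ rows and the lower blocks have two. Define a $2\times2$ matrix over $A_p$ by
\begin{equation*}
C=\Lambda''-\frac{\partial v}{\partial y}\,\Lambda'.
\end{equation*}
We have $\partial_iv=(\partial v/\partial y)\,\partial_iy$, so row operations in \eqref{eq-det} give
\begin{equation*}
c\,\varepsilon=\det(\partial_1y,\dots,\partial_ny)\cdot\det C.
\end{equation*}
It follows that $\det C\neq0$ and that
\begin{equation}\label{eq-inv}
\text{the entries of $\varepsilon\,C^{-1}$ belong to $A_p$.}
\end{equation}

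Next we approximate $v$, $C$ and $\varepsilon$ by rational functions of $y$. By the surjectivity of \eqref{eq-onto}, there exist a column $a$ of length two, a $2\times2$ matrix $G$ and a scalar $e$, all over $\OC_{n,y(p)}$, such that
\begin{equation}\label{eq-approx}
a(y)\equiv v,\qquad G(y)\equiv C,\qquad e(y)\equiv\varepsilon\pmod{\varepsilon^4A_p}.
\end{equation}
Differentiating the first congruence, we get
\begin{equation*}
Da(y)\equiv\frac{\partial v}{\partial y}\pmod{\varepsilon^3A_p},
\end{equation*}
where $Da$ is the Jacobian matrix of $a$. By \eqref{eq-jet}, we have $Y\equiv y+\varepsilon^2\Lambda's$ modulo $\varepsilon^4\AC$. Taylor's formula now yields
\begin{equation*}
a(Y)\equiv a(y)+\varepsilon^2Da(y)\Lambda's
\equiv v+\varepsilon^2\frac{\partial v}{\partial y}\Lambda's\pmod{\varepsilon^4\AC}.
\end{equation*}
Since $V\equiv v+\varepsilon^2\Lambda''s$, we obtain $V-a(Y)=\varepsilon^2Cs+\varepsilon^4\tau$ for some $\tau\in\AC^2$. By \eqref{eq-inv}, the column $\sigma=\varepsilon\,C^{-1}\tau$ belongs to $\AC^2$, and
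\begin{equation}\label{eq-num}
V-a(Y)=\varepsilon^2C\,(s+\varepsilon\sigma).
\end{equation}

Similarly, \eqref{eq-approx} and the congruence $Y\equiv y$ modulo $\varepsilon^2\AC$ imply that $e(Y)\equiv\varepsilon$ and $G(Y)\equiv C$ modulo $\varepsilon^2\AC$. Using \eqref{eq-inv} once more, we can write
\begin{equation*}
e(Y)=\varepsilon(1+\varepsilon\beta),\qquad G(Y)=C(I+\varepsilon H_0),
\end{equation*}
where $\beta\in\AC$, the matrix $H_0$ has entries in $\AC$, and $I$ is the $2\times2$ identity matrix. Therefore
\begin{equation}\label{eq-den}
e(Y)^2G(Y)=\varepsilon^2C\,(I+\varepsilon H)
\end{equation}
for some matrix $H$ over $\AC$. The matrix $I+\varepsilon H$ is invertible over $\AC$ because $\varepsilon(p)=0$. Thus the determinant of the matrix \eqref{eq-den} is a nonzero germ. In particular, $e$ and $\det G$ are nonzero rational functions, and the formula
\begin{equation*}
\zeta(x,t)=\bigl(x,\ e(x)^{-2}G(x)^{-1}(t-a(x))\bigr),\qquad (x,t)\in\R^n\times\R^2,
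\end{equation*}
defines a birational map of $\R^m$.

By \eqref{eq-num} and \eqref{eq-den}, on a dense open subset of a neighborhood of $(p,0)$ we have
\begin{equation*}
\zeta\circ\Phi=\bigl(Y,\ (I+\varepsilon H)^{-1}(s+\varepsilon\sigma)\bigr)=(Y,\ s+\varepsilon\sigma')
\end{equation*}
with $\sigma'\in\AC^2$. The right-hand side is analytic at $(p,0)$. Its differential there is
\begin{equation*}
\bigl(dy,\ ds+\sigma'(p,0)\,d\varepsilon\bigr).
\end{equation*}
This is invertible, since $d\varepsilon$ is a linear combination of $dy_1,\dots,dy_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-1-5}]
Let $\xi$, $\theta$ and $\omega$ be as in Section~\ref{sec-2}, and let $z^\alpha$, $q$ and $\partial_i$ be as in Proposition~\ref{prop-2-3}. Put
\begin{equation*}
\varepsilon=q^m.
\end{equation*}
Since $q\in\R[\xi]$, there is a nonzero polynomial $h$ with
\begin{equation*}
h(\xi)=q\,\varepsilon^2.
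\end{equation*}
Let $\iota$ be the $m\times2$ matrix formed by the last two columns of the identity matrix. Consider the map
\begin{equation*}
E_0\colon W\times\R^2\to\R^m,\qquad
E_0=\omega+q\,\varepsilon^2\iota s=\bigl(\xi,\ \theta+h(\xi)s_1,\ h(\xi)s_2\bigr).
\end{equation*}

Suppose that $q(p)\neq0$. Then the derivations $\partial/\partial\xi_i$ map $A_p$ into itself, so $\xi$ is a system of local coordinates at $p$. Hence both $E_0$ and $E$ are local diffeomorphisms along $\{p\}\times\R^2$. Such points $p$ are dense in $W$. Furthermore, $E$ is the composite of $E_0$ with the birational map
\begin{equation*}
(x,t_1,t_2)\mapsto(x,\ t_1,\ t_2/h(x)).
\end{equation*}
It thus suffices to prove that $E_0$ is locally birational.

For $s^0\in\R^2$, let $T_{s^0}$ be the polynomial automorphism $(x,t)\mapsto(x,t+h(x)s^0)$ of $\R^n\times\R^2$. Then
\begin{equation*}
E_0(w,s+s^0)=T_{s^0}(E_0(w,s)).
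\end{equation*}
Consequently, we only have to find a chart of the required form at each point $(p,0)$ with $q(p)=0$.

Choose $\alpha$ so that $\varphi^\alpha$ is an embedding at $p$, and omit $\alpha$ from the notation. Thus $z=P/Q$ and $\varphi=z(\omega)$. Put $Q_0=Q(\omega)$. Then $P(\omega)=Q_0\varphi$, and $q=Q_0b$ for some $b\in A$. Expanding the polynomials $P$ and $Q$ at $\omega$, we get
\begin{align*}
P\circ E_0&=Q_0\bigl(\varphi+\varepsilon^2b\,DP(\omega)\,\iota s+\varepsilon^4P_2\bigr),\\
Q\circ E_0&=Q_0\bigl(1+\varepsilon^2b\,DQ(\omega)\,\iota s+\varepsilon^4Q_2\bigr),
\end{align*}
where $P_2\in A[s]^m$ and $Q_2\in A[s]$. The factor $Q_0$ cancels in the quotient, and the remaining denominator is a unit of $\AC$. Hence $z\circ E_0$ extends to a germ $\Phi\in\AC^m$. This germ satisfies \eqref{eq-jet} with
\begin{equation*}
\Lambda=b\,\bigl(DP(\omega)-\varphi\,DQ(\omega)\bigr)\iota=q\,Dz(\omega)\,\iota.
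\end{equation*}
The first expression shows that the entries of $\Lambda$ belong to $A$.

By the chain rule in the field $L$, we have $\partial_i\varphi=Dz(\omega)\,\partial_i\omega$. Therefore
\begin{equation*}
(\partial_1\varphi,\dots,\partial_n\varphi,\Lambda)=Dz(\omega)\cdot(\partial_1\omega,\dots,\partial_n\omega,\,q\iota).
\end{equation*}
The last matrix is lower triangular, with all diagonal entries equal to $q$, while $\det Dz=\pm1$. The determinant of the left-hand side is thus $\pm q^m=\pm\varepsilon$, which gives \eqref{eq-det}.

Lemma~\ref{lem-3-2} now provides a birational map $\zeta$ such that $(\zeta\circ z)\circ E_0$ extends to an analytic chart at $(p,0)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-1-2}]
We may assume that $M$ is connected and has dimension $n\geq1$. By the Nash--Tognoli theorem, we may replace $M$ by a compact connected nonsingular real algebraic set $W$. Let $\xi$, $\theta$ and $h$ be as in Theorem~\ref{th-1-5}. Write $\dim N=k+1$, so that $k\geq1$. The map
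\begin{equation*}
\widetilde E\colon W\times\R\times\R^k\to\R^{n+1+k},\qquad
\widetilde E(w,s,u)=\bigl(\xi(w),\ \theta(w)+h(\xi(w))\,s,\ u\bigr),
\end{equation*}
is the product of $E$ with the identity map of $\R^{k-1}$. Hence it is locally birational.

Let $\chi_i\colon N_i\to\R\times\R^k$ be the charts of a directed birational atlas on $N$. They define an analytic structure on $N$, and the maps
\begin{equation*}
E_i=\widetilde E\circ(\mathrm{id}_W\times\chi_i)\colon W\times N_i\to\R^{n+1+k}
\end{equation*}
are locally birational.

Near a point of $N_i\cap N_j$ we have $\chi_j=g\circ\chi_i$, where $g$ is a birational map preserving the vector field $\partial/\partial s$. Thus
\begin{equation*}
g(s,u)=(s+c(u),\ \gamma(u))
\end{equation*}
for a rational function $c$ and a $k$-tuple $\gamma$ of rational functions on $\R^k$. Since $g$ is birational, so is $(s,u)\mapsto(s,\gamma(u))$, and hence so is $\gamma$. Consequently,
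\begin{equation*}
\widehat g(x,t,u)=\bigl(x,\ t+h(x)c(u),\ \gamma(u)\bigr)
\end{equation*}
is a birational map of $\R^n\times\R\times\R^k$. By construction, $E_j=\widehat g\circ E_i$ on the product of $W$ with a neighborhood of the given point. Lemma~\ref{lem-3-1} now yields a birational atlas on $W\times N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-1-3}]
The circle $\R/\Z$ has an atlas whose transition maps are translations. Its product with a birational atlas on $F$ is a directed birational atlas on $\SB^1\times F$. Since $\dim(\SB^1\times F)\geq2$, Theorem~\ref{th-1-2} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-1-1}]
Take $F=\SB^1$ in Corollary~\ref{cor-1-3}.
\end{proof}

\end{document}
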